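\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cU}{\mathcal{U}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{\bf\Large Strong Gaussian approximation with optimal exponents for positively associated random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

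\begin{abstract}
We couple a positively associated random field with a Gaussian field so that the sums over all rectangles are close simultaneously, with errors of Koml\'os--Major--Tusn\'ady type. For the pure phases of the Ising model at every noncritical point, and for the infinite cluster of supercritical bond percolation, the largest error in a cube of side $n$ is at most a power of $\log n$, in every dimension. For a stationary associated sequence with $q>2$ moments whose covariances have tail sums $O(r^{-a})$, the almost sure invariance principle holds with error $n^\rho$ up to logarithms, where $\rho=(a+q-1)/(aq+2q-2)$. This exponent is best possible, and we find the best exponent for fields as well. Earlier results had error $n^{1/2-\epsilon}$ for a small $\epsilon>0$. We also treat the voter model, the contact process and absolutely regular sequences.

These results come from a form of Stein's method that produces a coupling. It places a sum of dependent random vectors close to a normal vector in many directions at once, with a bound that depends only logarithmically on the number of directions and not at all on the dimension.
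\end{abstract}

\section{Introduction}
This paper concerns the joint Gaussian approximation of all the block sums of a positively associated random field. Write $[n]=\{1,\ldots,n\}$, and call a product of $d$ intervals of integers a rectangle. For random fields $X$ and $G$ on one probability space, let
\begin{equation}\label{Delta}
\Delta_n(X,G)=\max_{Q}\Big|\sum_{j\in Q}(X_j-\E X_j-G_j)\Big|,
\end{equation}
the maximum being over all rectangles $Q\subset[n]^d$. The block sums have size $n^{d/2}$, and we ask how much smaller $\Delta_n$ can be made when $G$ is Gaussian. The infimum of $\E\Delta_n$ over couplings is the $L^1$, or Wasserstein, distance between the two arrays of block sums in the supremum norm. For i.i.d.\ sequences the answer is due to Koml\'os, Major and Tusn\'ady \cite{KMT,Maj76}: it is $O(\log n)$ under an exponential moment and $o(n^{1/q})$ under $q>2$ moments.

Our examples are the four models studied by Goldstein and Wiroonsri \cite{GW}. The first is the ferromagnetic nearest-neighbor Ising model on $\mathbb{Z}^d$ at inverse temperature $\beta>0$ and field $h$. Here $X_j$ is the spin at $j$ under one of the infinite volume measures $\mu^{\pm}_{\beta,h}$ obtained from constant boundary conditions, and $\beta_c$ is the critical inverse temperature. The second is bond percolation with edge probability $\theta$ above the critical value $\theta_c$, where $X_j$ indicates that $j$ lies in an infinite cluster. In the other two the index is time. For the voter model we consider the time the origin spends in state one, and for the one dimensional supercritical contact process the time integral of an increasing function of finitely many sites.

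All four fields are \emph{positively associated} in the sense of \cite{EPW67}: any two bounded, coordinatewise nondecreasing functions of finitely many $X_j$ have nonnegative covariance. We use this property through Newman's inequality \cite{New84,BS07}. If $\phi$ and $\psi$ are functions of finitely many coordinates, with Lipschitz constants $\Lip_i$ in the $i$th coordinate, then
\begin{equation}\label{newman}
|\Cov(\phi(X),\psi(X))|\le\sum_{i,j}\Lip_i(\phi)\Lip_j(\psi)\Cov(X_i,X_j).
\end{equation}
For a second order stationary field we write
\[
\Cov(X_i,X_j)=R(i-j),\qquad A=\sum_{l\in\mathbb{Z}^d}R(l),\qquad u(r)=\sum_{|l|_\infty\ge r}R(l).
\]

Newman \cite{New80} proved that, under strict stationarity and $A<\infty$, the rescaled sums over disjoint blocks converge to independent normal variables. For a single sum under exponential decay, Birkel \cite{Bir88} and Bulinski \cite{Bul95} obtained Kolmogorov bounds that are optimal up to logarithms; see \cite{GP26} for the optimal rate in the high temperature Ising model. In \cite{GW}, Stein's method gives an $L^1$ bound of order $n^{-d/(2d+2)}$ for one standardized block sum, and a bound in a smooth function metric for a fixed number of blocks with small overlaps. Much less is known about all blocks together. The basic result is due to Yu, and in the stationary case reads as follows.

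\begin{theorem}[\cite{Yu96}]\label{yu}
Let $X$ be a strictly stationary, positively associated sequence with $q>2$ moments, for which $u(r)$ decays exponentially. Then for some $\epsilon>0$ one can couple $X$ with independent ${\cal N}(0,A)$ variables $G_j$ so that $\Delta_n(X,G)=O(n^{1/2-\epsilon})$ almost surely.
\end{theorem}

Balan \cite{Bal05} extended Theorem \ref{yu} to fields, and Bulinski and Shashkin \cite{BS07} to polynomial decay, again with a small gain $\epsilon$ in the exponent. For mixing sequences and their relatives, blocking and martingale methods do not go below $n^{1/4}$; see \cite{SL87,Gou10,MR12}. Better rates are known for functions of independent innovations \cite{BLW14} and for Markov chains \cite{MR15}, where conditioning or regeneration produces exact independence. Association provides no such structure.

We work under either of the following conditions, each of which defines a scale $\varepsilon_n$.
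\begin{itemize}
\item[(P)] For some $a>0$ and $2<q\le\infty$ we have $u(r)=O(r^{-ad})$ and $\sup_j\|X_j\|_q<\infty$. Then
\[
\varepsilon_n=n^{d\rho},\qquad\rho=\frac{a+q-1}{aq+2q-2},\qquad\text{with }\rho=\frac1{a+2}\text{ if }q=\infty.
\]
\item[(E)] The field is uniformly bounded and $u(r)$ decays exponentially. Then $\varepsilon_n=(\log 2n)^d$.
\end{itemize}
The exponent $\rho$ is always less than $1/2$, and tends to the i.i.d.\ value $1/q$ as $a\to\infty$.

\begin{theorem}\label{field}
Let $X$ be a positively associated, second order stationary field on $\mathbb{Z}^d$ satisfying {\rm(P)} or {\rm(E)}. The following hold with constants $C$ that do not depend on $n$.

{\rm(a)} There is a coupling of $X$ with independent ${\cal N}(0,A)$ variables $G_j$ such that
\[
\E\Delta_n(X,G)\le C\big(\varepsilon_n+n^{(d-1)/2}\big)(\log n)^{d+9/2}\quad\text{for all }n\ge2,
\]
and $\Delta_n(X,G)=O\big((\varepsilon_n+n^{(d-1)/2})(\log n)^{d+6}\big)$ almost surely.

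{\rm(b)} Suppose also that for some $c>0$ and all finitely supported $z$,
\begin{equation}\label{nondeg}
\Var\Big(\sum_jz_jX_j\Big)\ge c\sum_jz_j^2.
\end{equation}
Then for each $n\ge2$ there is a coupling of $X$ with a centered Gaussian field $G$ having covariance $R$ such that
\[
\E\Delta_n(X,G)\le C\varepsilon_n(\log n)^{d+5/2}.
\]
\end{theorem}

Proposition \ref{sharp} shows that the powers of $n$ in both parts are optimal, for every $d$, $a$ and $q$. We do not claim that the powers of $\log n$ are. For $d\ge3$ we know of no earlier polylogarithmic bound as in (b) even for independent signs; the set-indexed theorem of Rio \cite{Rio93} gives $n^{(d-1)/2}(\log n)^{1/2}$.

Theorem \ref{field} follows from a finite sample bound that involves no geometry. Let $\xi_1,\ldots,\xi_m$ be mean zero random variables with covariances $\sigma_{ij}$, and let $\sim$ be a symmetric, reflexive relation on $[m]$. Suppose that for positive constants $B_i$ and $B$,
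\begin{equation}\label{setting}
|\xi_i|\le B_i\quad\text{and}\quad\sum_{j:\,j\sim i}B_j\le B\qquad\text{for all }i\in[m].
\end{equation}
Let $\bv_1,\ldots,\bv_m$ lie in the Euclidean unit ball of $\mathbb{R}^p$, let $\cU$ be a nonempty finite subset of that ball, and set
\[
\bS=\sum_{i=1}^m\xi_i\bv_i,\qquad\Sigma=\Var(\bS),\qquad\|\by\|_{\cU}=\max_{\bu\in\cU}|\langle\bu,\by\rangle|,\qquad\ell=\log(3m+|\cU|).
\]
We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. For weights $w_i$ specified below, let $\kappa\ge1$ be such that, as quadratic forms,
\begin{equation}\label{kappa}
\sum_{i=1}^mw_i\bv_i\bv_i^{\mathsf T}\le\kappa(\Sigma+B^2I).
\end{equation}

\begin{theorem}\label{main}
Let $\xi_1,\ldots,\xi_m$ be positively associated and satisfy \eqref{setting}. Put $w_i=\sum_j\sigma_{ij}$ and $\delta=\sum_{i\not\sim j}\sigma_{ij}$. Then $\bS$ can be coupled with $\bG\sim{\cal N}({\bf0},\Sigma)$ so that, with an absolute constant $C$,
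\begin{equation}\label{mainbound}
\E\|\bS-\bG\|_{\cU}\le C\ell^{5/2}\Big(\kappa B+\frac{\delta}{B}\Big).
\end{equation}
\end{theorem}

For independent summands one may take $\kappa=1$ and $\delta=0$, whatever the dimension and the eigenvalues of $\Sigma$. To join couplings on successive blocks we need a conditional version, which also isolates what is used of association. For a tuple $J=(j_0,\ldots,j_k)$ of indices, with repetitions allowed, let $\xi_J=\prod_s\xi_{j_s}$ and $B_J=\prod_sB_{j_s}$.

\begin{theorem}\label{general}
Let $\xi=(\xi_1,\ldots,\xi_m)$ have mean zero and satisfy \eqref{setting}, and let $\zeta$ be a further random vector. Suppose there are numbers $\alpha_{ij}=\alpha_{ji}\ge0$ and $\delta_i\ge\sum_{j:\,j\not\sim i}\alpha_{ij}$ such that, for every tuple $J$,
\begin{equation}\label{cond}
|\E\xi_J|\le B_J\sum_{s=1}^k\frac{\alpha_{j_0j_s}}{B_{j_0}B_{j_s}}\qquad\text{and}\qquad|\Cov(\xi_J,\psi(\xi,\zeta))|\le B_J\sum_{s=0}^k\frac{\delta_{j_s}}{B_{j_s}}.
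\end{equation}
Here $\psi(x,z)$ is any measurable function that is bounded by $B$, is $1$-Lipschitz in each $x_l$, and does not depend on $x_l$ when $l\sim j_s$ for some $s$. Put $w_i=\sum_j\alpha_{ij}$ and $\delta=\sum_i\delta_i$.

Let $\Sigma'$ be a covariance matrix with $\|\Sigma'-\Sigma\|\le B^2$, and let $\bZ,\bZ'$ be standard normal in $\mathbb{R}^p$, independent of each other and of $(\xi,\zeta)$. Then for some $\tau\ge B$ there is a measurable function $\bG$ of $(\bS+\tau\bZ,\bZ',\zeta)$ that has distribution ${\cal N}({\bf0},\Sigma')$, is independent of $\zeta$, and satisfies \eqref{mainbound}.
\end{theorem}

On $\prod_i[-B_i,B_i]$ the monomial $\xi_J$ has $\Lip_j\le\sum_{s:j_s=j}B_J/B_{j_s}$. Also $\E\xi_J=\Cov(\xi_{j_0},\xi_{j_1}\cdots\xi_{j_k})$. So for associated variables \eqref{newman} gives \eqref{cond} with
\begin{equation}\label{assoc}
\zeta\text{ constant},\qquad\alpha_{ij}=\sigma_{ij},\qquad\delta_i=\sum_{j:\,j\not\sim i}\sigma_{ij},
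\end{equation}
and Theorem \ref{main} is a special case of Theorem \ref{general}.

The proof adds Gaussian noise to $\bS$ and transports mass along the resulting flow, as in \cite{OV00}. Estimating the velocity of such a flow by Stein's method is an idea of \cite{LNP15}, developed in \cite{Bon20,FK23}. Those works, like \cite{Zha18,EMZ20}, control norms such as $|\bS-\bG|$, which must grow with $p$. The new ingredient here is the choice of noise, with covariance $(\tau^2+t^2)I+t\Sigma^{1/2}$ at time $t$. It makes the main part of the velocity $O(1/t)$ in every direction, however widely the eigenvalues of $\Sigma$ are spread. We combine it with a high order Stein expansion of the kind found in \cite{Bar86,RR03,LA23}. The passage to rectangles uses the Haar system, which underlies \cite{KMT}, through a factorization familiar from discrepancy theory \cite{MNT20}.

Section \ref{fields} derives Theorem \ref{field} and proves its optimality. Sections \ref{ising}--\ref{contact} treat the four models, and Section \ref{mixing} gives an application without association. Theorem \ref{general} is proved in Section \ref{proofs}.

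\section{Applications}
In this section $c$ and $C$ denote positive constants that may depend on the law of the field, but not on $n$.

\subsection{Second order stationary positively associated fields}\label{fields}
We first express the block sums as linear functionals of one random vector.

\begin{lemma}\label{haar}
Let $n=2^k$. There are a basis $\{\bv_j:j\in[n]^d\}$ of $\mathbb{R}^{n^d}$ and vectors $\bu_Q$, indexed by the rectangles $Q\subset[n]^d$, all of norm at most one, such that
\begin{equation}\label{factor}
{\bf1}_Q(j)=(k+1)^d\langle\bu_Q,\bv_j\rangle.
\end{equation}
Moreover, setting $\bv_j={\bf0}$ for $j\notin[n]^d$, for all $l\in\mathbb{Z}^d$ we have
\begin{equation}\label{shift}
\Big\|\sum_{j\in\mathbb{Z}^d}(\bv_{j+l}-\bv_j)(\bv_{j+l}-\bv_j)^{\mathsf T}\Big\|\le C_d\,n^{d-1}\min(|l|_\infty,n).
\end{equation}
\end{lemma}

\begin{proof}
Let $d=1$. The Haar system consists of ${\bf1}_{[n]}$ and, for each dyadic interval of length at least two, the function equal to $1$ on its left half, $-1$ on its right half and $0$ elsewhere. It is an orthogonal basis, and each point of $[n]$ lies in the support of $k+1$ of its members. Expand ${\bf1}_Q=\sum_hc_hh$. The coefficient of ${\bf1}_{[n]}$ is at most one, and each of the $k$ levels has at most two nonzero coefficients, of modulus at most $1/2$. Hence
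\[
\bv_j=(k+1)^{-1/2}(h(j))_h\quad\text{and}\quad\bu_Q=(k+1)^{-1/2}(c_h)_h
\]
have norm at most one and satisfy \eqref{factor}. By orthogonality, $\|\sum_j\bv_j\bv_j^{\mathsf T}\|\le n$.

For each $j$, at most $2(k+1)$ functions have $h(j+l)\ne h(j)$, and each $h$ has total variation at most $4$. By the Cauchy--Schwarz inequality,
\[
\sum_j\langle\by,\bv_{j+l}-\bv_j\rangle^2\le2\sum_hy_h^2\sum_j(h(j+l)-h(j))^2\le16|l||\by|^2.
\]
For general $d$ take tensor products. When $l$ is parallel to an axis, the matrix in \eqref{shift} is a tensor product and has norm at most $16|l|n^{d-1}$. A general $l$ is a sum of $d$ such shifts, and the norm never exceeds $4n^d$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{field}:}
Assume $\E X_j=0$. With the voter model in mind, in part (a) we use only indices with positive coordinates. In place of stationarity we assume only that, for a symmetric function $R$ defining $A$ and $u$,
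\begin{equation}\label{almoststat}
\Cov(X_i,X_j)\le R(i-j)\quad\text{and}\quad\sum_{i,j\in[n]^d}\big(R(i-j)-\Cov(X_i,X_j)\big)\le C\varepsilon_n^2.
\end{equation}

\emph{Truncation.} Let $n$ be a power of two, let $\Lambda\subset[2n]^d$ be a cube of side $n$, and translate the vectors of Lemma \ref{haar} to $\Lambda$. Take $\cU=\{\bu_Q\}$, so that $\ell\le C\log2n$. Under (P) with $q<\infty$, set
\begin{equation}\label{rK}
r=\big\lceil n^{(q-2)/(aq+2q-2)}\big\rceil,\qquad K=n^{d(a+1)/(aq+2q-2)}.
\end{equation}
For bounded fields let $K$ be a bound on the $|X_j|$, with $r=\lceil n^{1/(a+2)}\rceil$ under (P) and $r=\lceil C\log2n\rceil$ under (E). Then
\begin{equation}\label{balance}
r^dK\le C\varepsilon_n,\qquad n^du(r)\le C\varepsilon_n^2,\qquad\text{and}\quad n^dr^dK^{2-q}\le C\varepsilon_n^2\ \text{ if }q<\infty.
\end{equation}
For $j\in\Lambda$, let $\xi_j$ be $\max(-K,\min(X_j,K))$ minus its mean, and let $\xi_j'=X_j-\xi_j$. Both are nondecreasing functions of $X_j$, and $\xi_j'=0$ for bounded fields. Declare $i\sim j$ when $|i-j|_\infty<r$, and put $B_j=2K$. Then \eqref{setting} holds whenever $B\ge C\varepsilon_n$, and $\sum_{i\not\sim j}\sigma_{ij}\le C\varepsilon_n^2$.

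If $q<\infty$ then $\|\xi_j'\|_{q/(q-1)}\le CK^{2-q}$. Association and H\"older's inequality give
\[
0\le\Cov(\xi_i',\xi_j')\le\Cov(X_i,X_j)-\sigma_{ij}\le\min\big(R(i-j),CK^{2-q}\big).
\]
By \eqref{balance} the right side sums to at most $C\varepsilon_n^2$ over $i,j\in\Lambda$. So in all cases, with $\Sigma_R=\sum_{i,j\in\Lambda}R(i-j)\bv_i\bv_j^{\mathsf T}$ and using \eqref{almoststat},
\begin{equation}\label{trunc}
\E\Big|\sum_{j\in\Lambda}\xi_j'\bv_j\Big|^2\le C\varepsilon_n^2\qquad\text{and}\qquad\|\Sigma_R-\Sigma\|\le C\varepsilon_n^2.
\end{equation}
Any random vector $\bG$ can be written uniquely as $\sum_jG_j\bv_j$. By \eqref{factor} and \eqref{trunc},
\begin{equation}\label{toblocks}
\E\max_{Q\subset\Lambda}\Big|\sum_{j\in Q}(X_j-G_j)\Big|\le C(\log2n)^d\big(\E\|\bS-\bG\|_{\cU}+\varepsilon_n\big).
\end{equation}

\emph{Part (b).} We may assume that $n$ is a power of two, and take $\Lambda=[n]^d$. Apply Theorem \ref{general} with the choices \eqref{assoc}, $B=C\varepsilon_n$ and $\Sigma'=\Sigma_R$. Since $w_j\le A$, \eqref{nondeg} and \eqref{trunc} give
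\[
\sum_jw_j\bv_j\bv_j^{\mathsf T}\le\frac Ac\,\Sigma_R\le\frac Ac(\Sigma+B^2I),
\]
so $\kappa$ is bounded. The $G_j$ have covariance $R$, and \eqref{mainbound} and \eqref{toblocks} yield (b).

\emph{Part (a).} Now take $\Sigma'=A\sum_j\bv_j\bv_j^{\mathsf T}$, which corresponds to independent ${\cal N}(0,A)$ coefficients. We have
\begin{equation}\label{dirichlet}
\Sigma'-\Sigma_R=\frac12\sum_lR(l)\sum_{j\in\mathbb{Z}^d}(\bv_{j+l}-\bv_j)(\bv_{j+l}-\bv_j)^{\mathsf T}.
\end{equation}
By \eqref{shift}, the norm of this matrix is at most a constant times
\begin{equation}\label{surface}
n^{d-1}\sum_lR(l)\min(|l|_\infty,n)=n^{d-1}\sum_{s=1}^nu(s)\le C(n^{d-1}+\varepsilon_n^2).
\end{equation}
The inequality is clear when $u$ is summable. Otherwise $ad\le1$, the left side is $O(n^{d(1-a)}\log2n)$, and $1-a<2/(a+2)\le2\rho$. A constant times \eqref{surface} also bounds $\sum_{i\in\Lambda,j\notin\Lambda}R(i-j)$. Thus for $B=b_n:=C(\varepsilon_n+n^{(d-1)/2})$ with $C$ large, \eqref{setting} holds and
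\begin{equation}\label{bn}
\|\Sigma'-\Sigma\|\le b_n^2,\qquad\sum_{i\not\sim j}\sigma_{ij}\le b_n^2,\qquad\sum_{i\in\Lambda,\,j\notin\Lambda}R(i-j)\le b_n^2.
\end{equation}
In particular \eqref{kappa} holds with $\kappa=1$.

Partition the positive orthant into the cube $[1]^d$ and the $2^d-1$ cubes of side $2^s$ that make up $[2^{s+1}]^d\setminus[2^s]^d$, for $s\ge0$. List them as $\Lambda_1,\Lambda_2,\ldots$, with sides $n_1\le n_2\le\cdots$. We apply Theorem \ref{general} to these cubes in turn, each time with new vectors $\bZ_k,\bZ_k'$ independent of everything else, and with
\[
\zeta=\zeta_k=(\bS_l+\tau_l\bZ_l,\ \bZ_l')_{l<k}.
\]

To check \eqref{cond} for $\Lambda_k$, integrate the $\bZ_l$ and $\bZ_l'$ out of $\psi(\xi,\zeta_k)$. The result is a function of the truncated variables in $\Lambda_1\cup\cdots\cup\Lambda_k$, and these are associated. Since $|\psi|\le b_{n_k}$, Gaussian smoothing makes its Lipschitz constant in a variable from $\Lambda_l$, $l<k$, at most $b_{n_k}/\tau_l\le b_{n_k}/b_{n_l}$. By \eqref{newman}, condition \eqref{cond} therefore holds with $\alpha_{ij}=\sigma_{ij}$ and
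\[
\delta_j=\sum_{i\in\Lambda_k:\,i\not\sim j}\sigma_{ij}+\sum_{l<k}\frac{b_{n_k}}{b_{n_l}}\sum_{i\in\Lambda_l}R(i-j).
\]
By \eqref{bn}, $\delta\le kb_{n_k}^2$, and $k\le C\log2n_k$.

The resulting $\bG_k$ is independent of $\zeta_k$, which determines $\bG_1,\ldots,\bG_{k-1}$. Hence all the $G_j$ are independent. By \eqref{mainbound} and \eqref{toblocks}, the expected maximal error in $\Lambda_k$ is at most $Cb_{n_k}(\log2n_k)^{d+7/2}$. The cube $[n]^d$ meets $O(\log n)$ of the $\Lambda_k$, all of side at most $n$, which proves the bound on $\E\Delta_n$. The almost sure bound follows from Markov's inequality and the Borel--Cantelli lemma along powers of two, since $\Delta_n$ is nondecreasing. \hfill$\Box$

\begin{proposition}\label{sharp}
{\rm(a)} For all $d\ge1$, $a>0$ and $2<q\le\infty$ there is a strictly stationary, positively associated field $X$ satisfying {\rm(P)} and \eqref{nondeg} with the following property. Under any coupling with a centered stationary Gaussian field $G$ having absolutely summable covariances,
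\[
\E\Delta_n(X,G)\ge cn^{d\rho}(\log n)^{-2}
\]
for all large $n$. Almost surely, $\Delta_n(X,G)$ obeys the same lower bound infinitely often.

{\rm(b)} Let $d\ge2$, and let $X$ be strictly stationary and positively associated, with $A<\infty$ and $R(l)>0$ for some $l\ne0$. Under any coupling with independent ${\cal N}(0,A)$ variables, $\E\Delta_n\ge cn^{(d-1)/2}$ for all large $n$.
\end{proposition}

\begin{proof}
(a) Let $n_k=2^k$, and let $r_k,K_k$ be given by \eqref{rK} at $n=n_k$. If $q=\infty$, take $r_k=\lceil n_k^{1/(a+2)}\rceil$ and $K_k=1$. Let $\pi_{k,i}$, for $k\ge1$ and $i\in\mathbb{Z}^d$, be independent Poisson variables with means $n_k^{-d}$. Let $Y_j^{(k)}$ be the sum of $\pi_{k,i}$ over those $i$ with $j\in i+[r_k]^d$. Put
\[
Y_j=\sum_kk^{-2}K_kY_j^{(k)}\ \text{ if }q<\infty,\qquad Y_j=\min\Big(1,\sum_kY_j^{(k)}\Big)\ \text{ if }q=\infty,
\]
and let $X_j$ be $Y_j$ plus an independent random sign. The signs give \eqref{nondeg}, and $X$ is associated because it is a nondecreasing function of independent variables.

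For $q<\infty$ we have $\E(K_kY_j^{(k)})^q\le CK_k^qr_k^dn_k^{-d}\le C$, so $\|X_j\|_q<\infty$. The covariances of $Y^{(k)}$ vanish at distance $r_k$ or more, and sum to $r_k^{2d}n_k^{-d}$. Using \eqref{newman} when $q=\infty$, we obtain
\[
u(r)\le\sum_{k:\,r_k>r}K_k^2r_k^{2d}n_k^{-d}\le C\sum_{k:\,r_k>r}r_k^{-ad}\le Cr^{-ad}.
\]

With probability $1-e^{-1}$, independently for different $k$, some $i\in[n_k]^d$ has $\pi_{k,i}\ge1$. For large $k$ the sum of $Y_j-\E Y_j$ over the cube $i+[r_k]^d\subset[2n_k]^d$ is then at least $ck^{-2}n_k^{d\rho}$. Here we use that $k^{-2}K_k\to\infty$ if $q<\infty$, and that $\E Y_j<1$ if $q=\infty$. On the other hand, the largest absolute sum of the signs, or of the $G_j$, over these $n_k^d$ cubes has mean at most $C(kr_k^d)^{1/2}\le Ck^{1/2}n_k^{d\rho/2}$. This proves the bound in mean, and the two Borel--Cantelli lemmas give the almost sure one.

(b) Say $l_1\ne0$, and let $Q=\{1\}\times[n]^{d-1}$. By Newman's theorem \cite{New80}, the centered sum of $X$ over $Q$, divided by $n^{(d-1)/2}$, converges to a normal law with variance $\sum_{i:\,i_1=0}R(i)<A$. The corresponding Gaussian sum has law ${\cal N}(0,A)$, so the $L^1$ distance between the two stays bounded away from zero.
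\end{proof}

\subsection{The Ising and percolation models}\label{ising}

\begin{corollary}\label{corising}
Let $d\ge2$. Let $X$ be the spin field under $\mu^{\pm}_{\beta,h}$ with $(\beta,h)\ne(\beta_c,0)$, or the indicator field of the infinite cluster with $\theta_c<\theta<1$. For each $n\ge2$ there is a coupling with a centered Gaussian field $G$ of the same covariance such that
\[
\E\Delta_n(X,G)\le C(\log n)^{2d+5/2}.
\]
For approximation by independent ${\cal N}(0,A)$ variables, the smallest possible value of $\E\Delta_n$ is $n^{(d-1)/2}$ up to powers of $\log n$.
\end{corollary}

In particular, take any number of blocks in $[n]^d$, with any overlaps, and divide their centered sums by $n^{d/2}$. This vector is within $Cn^{-d/2}(\log n)^{2d+5/2}$ of a normal vector in the $L^1$ distance for the supremum norm.

\begin{proof}
Both fields are bounded, stationary and associated \cite{New80}. For the Ising model, exponential decay of covariances at all noncritical points was completed in \cite{DGR20}, following \cite{LP68,ABF87} and the classical planar results. For percolation it follows from \cite{CCGKS89,GM90}. Thus (E) holds. Neither field is independent, so $R(l)>0$ for some $l\ne0$ by \eqref{newman}. It remains to check \eqref{nondeg}.

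Given the spins of one parity, those of the other parity are independent, with variances bounded below. Applying the conditional variance formula for each parity gives \eqref{nondeg}.

For percolation, let $E_j$ be the event that all edges of the cube $j+\{-1,0,1\}^d$ not incident to $j$ are open. Let $O_j$ be the event that some edge at $j$ is open, and set $g_j={\bf1}_{E_j}({\bf1}_{O_j}-P(O_j))$. On $E_j$ the variables $X_i$ with $i\ne j$ do not depend on the edges at $j$, so $\Cov(X_i,g_j)=0$ for such $i$. For a neighbor $j'$ of $j$,
\[
\Cov(X_j,g_j)=P(E_j,\,X_{j'}=1)\Var({\bf1}_{O_j})=:c_0,
\]
which is positive by Harris' inequality. The $g_j$ are bounded and have a finite range of dependence. Hence
\[
c_0|z|^2=\Cov\Big(\sum_jz_jX_j,\sum_jz_jg_j\Big)\le C|z|\,\Var\Big(\sum_jz_jX_j\Big)^{1/2},
\]
which is \eqref{nondeg}. Now apply Theorem \ref{field} and Proposition \ref{sharp}(b).
\end{proof}

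\subsection{The voter model}
Let $\eta_t$ be the nearest-neighbor voter model on $\mathbb{Z}^d$, started from independent Bernoulli$(\theta)$ opinions, and let $T_t=\int_0^t\eta_s(0)\,ds$. For a rate one simple random walk from the origin, let $L$ be the last time at the origin, and $L_t$ the last such time in $[0,t]$.

\begin{corollary}
For $d\ge5$ the voter model can be coupled with a standard Brownian motion $W$ so that, with $A=2\theta(1-\theta)\E L$,
\[
T_t-\theta t-\sqrt A\,W_t=O\big(t^{2/d}(\log t)^7\big)\quad\text{almost surely.}
\]
\end{corollary}

\begin{proof}
The sequence $X_j=T_j-T_{j-1}$ is bounded and associated \cite{CG84}. By \cite{CG83}, $P(L>x)=O(x^{1-d/2})$ and
\[
\Cov(\eta_s(0),\eta_t(0))=\theta(1-\theta)P(L_{s+t}>|t-s|).
\]
Put $R(l)=\theta(1-\theta)\int_0^1\int_l^{l+1}P(L>|t-s|)\,dt\,ds$. Then $\sum_lR(l)=A$, and the one dimensional condition (P) holds with $a=d/2-2$ and $q=\infty$. Thus $\varepsilon_n=n^{2/d}$. Since
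\[
0\le P(L>|t-s|)-P(L_{s+t}>|t-s|)\le P(L>s+t),
\]
the sum in \eqref{almoststat} is at most $\int_0^{2n}xP(L>x)\,dx$. This is $O(n^{1/2})$ for $d=5$ and $O(\log n)$ for $d\ge6$, so \eqref{almoststat} holds. Apply Theorem \ref{field}(a) and interpolate the Gaussian sums by Brownian bridges, at an almost sure cost of $O(\sqrt{\log t})$.
\end{proof}

The exponent $2/d$ uses only the covariances, and we do not claim that it is optimal for this model.

\subsection{The contact process}\label{contact}
Now let $\eta_t$ be the supercritical contact process on $\mathbb{Z}$, started from its upper invariant measure. Let $f$ be an increasing function of finitely many sites, and put $D_t=\int_0^tf(\eta_s)\,ds$.

\begin{corollary}
With $A=\lim_{t\to\infty}\Var(D_t)/t$, the contact process can be coupled with a standard Brownian motion $W$ so that $D_t-\E D_t-\sqrt A\,W_t=O((\log t)^8)$ almost surely.
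\end{corollary}

\begin{proof}
The sequence $X_j=D_j-D_{j-1}$ is bounded and stationary. It is associated and has exponentially decaying covariances, by Lemmas 1 and 2 of \cite{Sch86} and their proofs; see also Section 2.4 of \cite{GW}. Apply Theorem \ref{field}(a) under (E), and interpolate as before.
\end{proof}

\subsection{Absolutely regular sequences}\label{mixing}
For a strictly stationary sequence and $r\ge1$, let $\beta(r)$ be the total variation distance between the joint law of $(X_j)_{j\le0}$ and $(X_j)_{j\ge r}$ and the product of their laws. Set $\beta(0)=1$.

\begin{theorem}
Let $X$ be a bounded, strictly stationary sequence with $\beta(r)=O(r^{-1-a})$ for some $a>0$, and with $A=\sum_l\Cov(X_0,X_l)>0$. Then $X$ can be coupled with independent ${\cal N}(0,A)$ variables so that $\Delta_n=O(n^{1/(a+2)}(\log n)^7)$ almost surely. If $\beta(r)$ decays exponentially, the error is $O((\log n)^8)$.
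\end{theorem}

\begin{proof}
Assume $\E X_j=0$ and $|X_j|\le1$. We follow the proof of Theorem \ref{field}(a) for bounded fields with $d=1$. Take $\xi_j=X_j$ and $B_j=1$, with $r$, $\varepsilon_n$ and $\zeta_k$ as there, and $B=C\varepsilon_n$. Only the hypotheses of Theorem \ref{general} need a new check.

If a set of indices is split into successive groups by $g$ gaps of length at least $s$, the joint law of the groups is within $g\beta(s)$ of the product law. Separating $j_0$ from the entries of $J$ on its two sides gives the first part of \eqref{cond}, with $\alpha_{ij}=4\beta(|i-j|)$.

For the second part, suppose no entry of $J$ is among the first $r$ indices of $\Lambda$. After the auxiliary normal vectors are integrated out, $\psi$ depends only on variables at distance at least $r$ from $J$. These are separated from the entries of $J$ by at most $2(k+1)$ gaps, so the covariance is at most $12(k+1)B\beta(r)$ in modulus. For other tuples it is at most $2B$. We may therefore take
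\[
\delta_i=12B\beta(r)+2B\,{\bf1}(i\text{ is among the first }r\text{ indices})+4\sum_{|l|\ge r}\beta(|l|),
\]
and then $\delta\le CB^2$.

Finally, \eqref{dirichlet} remains valid, and \eqref{surface} holds with $4\beta(|l|)\ge|R(l)|$ in place of $R(l)$. So $\|\Sigma'-\Sigma\|\le B^2$, and \eqref{kappa} holds with $\kappa=4A^{-1}\sum_l\beta(|l|)$.
\end{proof}

\section{Proofs of main theorems}\label{proofs}
We now prove Theorem \ref{general}, and with it Theorem \ref{main}. In this section $C$ denotes an absolute constant. We need a Stein expansion, a transport lemma and two facts about Hermite polynomials.

Call $J=(j_0,\ldots,j_k)$ a \emph{chain of order $k$} if every entry after the first is related by $\sim$ to an earlier entry. Let $T$ be a nonempty set of positions. Summing over the chains of order $k$ with prescribed entries in $T$,
\begin{equation}\label{count}
\sum_J\prod_{s\notin T}B_{j_s}\le((k+1)B)^{k+1-|T|}.
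\end{equation}
Indeed, $\sim$ induces a connected graph on the positions of a chain, which contains a spanning forest rooted at $T$. There are at most $(k+1)^{k+1-|T|}$ such forests, and for each we sum from the leaves inward using \eqref{setting}.

For functions on $\mathbb{R}^p$ let $\partial_j=\langle\bv_j,\nabla\rangle$. For a chain let $\partial_J=\partial_{j_1}\cdots\partial_{j_k}$, the entry $j_0$ being omitted.

\begin{lemma}\label{expansion}
Assume \eqref{setting} and \eqref{cond}, and let $M\ge3$ be an integer. There are real numbers $c_J$, indexed by the chains of orders $2,\ldots,M-1$, with the following properties.

{\rm(a)} For every order $k$, position $s$ and index $j$,
\[
\sum_{J\text{ of order }k:\ j_s=j}|c_J|\le(27kB)^{k-1}w_j.
\]

{\rm(b)} Let $0<\lambda\le1/(12MB)$. Let $F_1(\by,z),\ldots,F_m(\by,z)$ be measurable and smooth in $\by$, with $|\partial_{l_1}\cdots\partial_{l_k}F_i|\le\lambda^k$ for all indices and all $0\le k\le M$. Then, with all functions evaluated at $(\bS,\zeta)$,
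\[
\Big|\sum_i\E\Big[\xi_iF_i-\sum_j\sigma_{ij}\partial_jF_i\Big]-\sum_Jc_J\,\E\,\partial_JF_{j_0}\Big|\le\frac{5\delta}B+mB2^{-M}.
\]
\end{lemma}

\begin{proof}
We suppress $\zeta$. A \emph{term} attached to a chain $J$ is an expression $\gamma\,\E[\xi_I\,\partial_JF_{j_0}(\bS)]$. Here $I$ is a nonempty final segment of $J$. The coefficient $\gamma$ is a number in $[-1,1]$ times a product of moments $\E\xi_{I'}$, over segments $I'$ that partition the rest of $J$. In particular $|\gamma|B_I\le B_J$. We start from the terms $\E[\xi_iF_i(\bS)]$, of order zero.

Consider a term of order $k<M$, and write $h=\partial_JF_{j_0}$. Let $N(I)$ be the set of indices related to some entry of $I$, and let $\mathbf{D}=\sum_{l\in N(I)}\xi_l\bv_l$. Expand $h(\bS-\mathbf{D})$ about $\bS$ by Taylor's formula, with remainder of order $M-k$. Multiplying by $\xi_I-\E\xi_I$ and taking expectations gives
\begin{align}
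\E[\xi_Ih(\bS)]={}&\E\xi_I\,\E h(\bS)+\Cov(\xi_I,h(\bS-\mathbf{D}))+e\nonumber\\
&-\sum_{n=1}^{M-k-1}\frac{(-1)^n}{n!}\sum_{l_1,\ldots,l_n\in N(I)}\E\big[(\xi_I-\E\xi_I)\,\xi_{l_1}\cdots\xi_{l_n}\,\partial_{l_1}\cdots\partial_{l_n}h(\bS)\big],\label{step}
\end{align}
where $|e|\le2\lambda^MB_I\big(\sum_{l\in N(I)}B_l\big)^{M-k}$.

After multiplication by $\gamma$, each summand in the second line is a sum of two terms attached to the longer chain $(J,l_1,\ldots,l_n)$. Apply \eqref{step} to these in turn. The procedure stops, since the order increases and stays below $M$. By induction at most $3^k$ terms are attached to a given chain of order $k$, because $2\sum_{k'<k}3^{k'}\le3^k$.

Let $c_J$ be the sum of $\gamma\,\E\xi_I$ over the terms attached to $J$. It does not depend on the $F_i$. It vanishes for order zero, and equals $\sigma_{ij}$ for the chain $(i,j)$. For any position $s$, apply the first part of \eqref{cond} to the segment containing $s$, and bound the other moments trivially. This gives
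\[
|c_J|\le3^kB_J\sum_{s'\ne s}\frac{\alpha_{j_sj_{s'}}}{B_{j_s}B_{j_{s'}}}.
\]
By \eqref{count} with $T=\{s,s'\}$, the sum in (a) is at most $3^kk((k+1)B)^{k-1}w_j$. This proves (a).

For (b) there are three errors to bound. First, as a function of $\xi$, the quantity $h(\bS-\mathbf{D})$ does not depend on the coordinates in $N(I)$. It is bounded by $\lambda^k$ and has Lipschitz constants at most $\lambda^{k+1}\le\lambda^k/B$. So the second part of \eqref{cond} gives
\[
|\gamma\,\Cov(\xi_I,h(\bS-\mathbf{D}))|\le\frac{\lambda^k}B\,B_J\sum_{s=0}^k\frac{\delta_{j_s}}{B_{j_s}}.
\]
By \eqref{count} with $T=\{s\}$, these covariances contribute in total at most
\[
\frac\delta B\sum_{k<M}(k+1)\big(3(k+1)B\lambda\big)^k\le\frac{4\delta}B.
\]
Second, the remainders $\gamma e$ contribute at most
\[
(3\lambda)^M\sum_{J\text{ of order }M}B_J\le mB\big(3(M+1)B\lambda\big)^M\le mB2^{-M}.
\]
Third, the pairs $i\not\sim j$ do not occur as chains. As $|\sigma_{ij}|\le\alpha_{ij}$, they contribute at most $\lambda\delta\le\delta/B$.
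\end{proof}

The next lemma is a conditional form of the transport argument of \cite{OV00}. A dot denotes differentiation in $t$.

\begin{lemma}\label{transport}
Let $\bS$ be bounded, and let $\bZ$ be standard normal and independent of $(\bS,\zeta)$. Let $\bU_t=\Gamma_t(\bS+N_t^{1/2}\bZ)$, where the matrices $\Gamma_t$ and $N_t$ are positive definite and smooth in $t\ge0$. Then there is a continuously differentiable process $\bV_t$, a measurable function of $(\bU_0,\zeta)$, such that $\bV_0=\bU_0$ and, for every $t$,
\[
(\bV_t,\dot\bV_t,\zeta)\overset{d}{=}\big(\bU_t,\E[\dot\bU_t\,|\,\bU_t,\zeta],\zeta\big).
\]
\end{lemma}

\begin{proof}
Condition on $\zeta$ throughout. Eliminating $\bZ$ shows that $\dot\bU_t$ is a linear function of $(\bU_t,\bS)$. By Bayes' formula and the boundedness of $\bS$, the function $\E[\bS\,|\,\bU_t=\by]$ is smooth in $(t,\by)$, and its gradient in $\by$ is bounded, uniformly on compact time intervals. The same is then true of $\mathbf{b}_t(\by)=\E[\dot\bU_t\,|\,\bU_t=\by]$. Thus $\dot\by=\mathbf{b}_t(\by)$ has a global flow $\Psi_{s,t}$, which depends measurably on $\zeta$. Set $\bV_t=\Psi_{0,t}(\bU_0)$.

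For $\phi$ smooth with compact support, $g(s,\by)=\phi(\Psi_{s,t}(\by))$ satisfies $\partial_sg+\langle\mathbf{b}_s,\nabla g\rangle=0$. Hence
\[
\frac d{ds}\E g(s,\bU_s)=\E\big[\partial_sg(s,\bU_s)+\langle\dot\bU_s,\nabla g(s,\bU_s)\rangle\big]=0.
\]
Comparing $s=0$ with $s=t$ shows that $\bV_t$ and $\bU_t$ have the same law given $\zeta$. Finally $\dot\bV_t=\mathbf{b}_t(\bV_t)$.
\end{proof}

Let $\varphi$ be the standard normal density on $\mathbb{R}^p$. For a $k$-tensor $\Theta$ with Hilbert--Schmidt norm $|\Theta|$, let $H_k(\Theta)=(-1)^k\langle\Theta,\nabla^k\varphi(\bZ)\rangle/\varphi(\bZ)$. This variable lies in the $k$th Wiener chaos and has $L^2$ norm at most $\sqrt{k!}\,|\Theta|$. By hypercontractivity \cite[Theorem 5.10]{Jan97},
\begin{equation}\label{hyper}
\|H_k(\Theta)\|_\nu\le(\nu k)^{k/2}|\Theta|\qquad\text{for }\nu\ge2.
\end{equation}
If $f$ is bounded, $N$ is positive definite and $F(\by)=\E f(\by+N^{1/2}\bZ)$, then differentiating the normal density gives
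\begin{equation}\label{parts}
\partial_{l_1}\cdots\partial_{l_k}F(\by)=\E\big[f(\by+N^{1/2}\bZ)\,H_k(\tilde\bv_{l_1}\otimes\cdots\otimes\tilde\bv_{l_k})\big],\qquad\tilde\bv_l=N^{-1/2}\bv_l.
\end{equation}

\bigskip
\noindent{\bf Proof of Theorem \ref{general}:}
Let $M=\lceil2\ell\rceil$, so that $3\le M\le3\ell$ and $m2^{-M}\le1$. Let $\tau=C_1B\ell^2$, with $C_1$ a large absolute constant.

\emph{The interpolation.} For $t\ge0$ define
\begin{gather*}
N_t=(\tau^2+t^2)I+t\Sigma^{1/2},\qquad\Gamma_t=(\Sigma+N_0)^{1/2}(\Sigma+N_t)^{-1/2},\\
P_t=-\dot\Gamma_t=\tfrac12\Gamma_t\dot N_t(\Sigma+N_t)^{-1}.
\end{gather*}
These matrices are functions of $\Sigma$, so they are symmetric and commute. Let $\bY_t=\bS+N_t^{1/2}\bZ$ and $\bU_t=\Gamma_t\bY_t$. Then
\begin{equation}\label{velocity}
\bU_0=\bS+\tau\bZ,\qquad\lim_{t\to\infty}\bU_t=(\Sigma+\tau^2I)^{1/2}\bZ,\qquad\dot\bU_t=P_t\big(\Sigma N_t^{-1/2}\bZ-\bS\big).
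\end{equation}

Every eigenvalue $s$ of $\Sigma^{1/2}$ is at most $mB$. Put $t_*=mB+\tau$. The corresponding eigenvalue of $\Gamma_t$ is at most $\min(1,t_*/t)$, and
\[
\frac{t+s/2}{s^2+\tau^2+t^2+ts}\le\frac1{\sqrt{s^2+\tau^2+t^2}},\qquad\frac{s+B}{\tau^2+t^2+ts}\le\min\Big(\frac1t,\frac{t_*}{\tau^2}\Big).
\]
Therefore
\begin{equation}\label{Pnorm}
\|P_t\|\le\frac{\min(1,t_*/t)}{\max(\tau,t)}.
\end{equation}
Using \eqref{kappa}, for $|\by|\le1$ we also have
\begin{equation}\label{frames}
\sum_jw_j\langle P_t\by,\bv_j\rangle^2\le\kappa\min\Big(1,\frac{t_*}t\Big)^2,\qquad\sum_jw_j\langle N_t^{-1}\by,\bv_j\rangle^2\le\kappa\min\Big(\frac1t,\frac{t_*}{\tau^2}\Big)^2.
\end{equation}
Let $\chi(t)=\min(1,t_*/t)\min(1/t,t_*/\tau^2)$. Since $t_*/\tau\le m+1$,
\begin{equation}\label{integrals}
\int_0^\infty\|P_t\|\,dt\le C\ell\qquad\text{and}\qquad\int_0^\infty\chi(t)\,dt\le C\ell.
\end{equation}

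\emph{The Stein expansion of the velocity.} Fix $t>0$, and write $\tilde\bv_j=N_t^{-1/2}\bv_j$, so that $|\tilde\bv_j|\le1/\tau$. With the $c_J$ of Lemma \ref{expansion}, define
\[
\bW_t=\sum_{k=2}^{M-1}\ \sum_{J\text{ of order }k}c_J\,H_k(\tilde\bv_{j_1}\otimes\cdots\otimes\tilde\bv_{j_k})\,P_t\bv_{j_0}.
\]
Let $\mathbf{f}(\by,z)$ be measurable with values in the unit ball of $\mathbb{R}^p$, and put
\[
F_i(\by,z)=\|P_t\|^{-1}\,\E\big\langle P_t\bv_i,\mathbf{f}(\by+N_t^{1/2}\bZ,z)\big\rangle.
\]
By \eqref{parts}, derivatives of order $k\le M$ are bounded by $\sqrt{k!}\,\tau^{-k}$. So Lemma \ref{expansion}(b) applies with $\lambda=\sqrt M/\tau$, once $C_1$ is large. Since $\Sigma N_t^{-1/2}\bZ=\sum_{i,j}\sigma_{ij}\langle\tilde\bv_j,\bZ\rangle\bv_i$, \eqref{velocity} and \eqref{parts} give
\[
\E\big\langle\dot\bU_t+\bW_t,\mathbf{f}(\bY_t,\zeta)\big\rangle=\|P_t\|\Big(\sum_Jc_J\,\E\,\partial_JF_{j_0}-\sum_i\E\Big[\xi_iF_i-\sum_j\sigma_{ij}\partial_jF_i\Big]\Big).
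\]
Taking the supremum over $\mathbf{f}$, we obtain
\[
\E\big|\E[\dot\bU_t+\bW_t\,|\,\bY_t,\zeta]\big|\le\|P_t\|\Big(\frac{5\delta}B+B\Big).
\]
Conditioning on $\bY_t$ is the same as conditioning on $\bU_t$, and $\|\cdot\|_{\cU}\le|\cdot|$. By Jensen's inequality,
\begin{equation}\label{split}
\E\big\|\E[\dot\bU_t\,|\,\bU_t,\zeta]\big\|_{\cU}\le\E\|\bW_t\|_{\cU}+\|P_t\|\Big(\frac{5\delta}B+B\Big).
\end{equation}

\emph{The main part of the velocity.} Fix $\bu\in\cU$, and write $a_j=\langle P_t\bu,\bv_j\rangle$ and $g_{ij}=\langle\tilde\bv_i,\tilde\bv_j\rangle=\langle N_t^{-1}\bv_i,\bv_j\rangle$. Then
\[
\langle\bu,\bW_t\rangle=\sum_{k=2}^{M-1}H_k(\Theta_k),\qquad\Theta_k=\sum_{J\text{ of order }k}c_Ja_{j_0}\,\tilde\bv_{j_1}\otimes\cdots\otimes\tilde\bv_{j_k}.
\]
By $2|a_{j_0}a_{j_0'}|\le a_{j_0}^2+a_{j_0'}^2$ and symmetry,
\[
|\Theta_k|^2=\sum_{J,J'}c_Jc_{J'}a_{j_0}a_{j_0'}\prod_{s=1}^kg_{j_sj_s'}\le\sum_J|c_J|a_{j_0}^2\sum_{J'}|c_{J'}|\prod_{s=1}^k|g_{j_sj_s'}|.
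\]
As $k\ge2$ and $|g_{ij}|\le\tau^{-2}$, the last product is at most $\tau^{-2(k-2)}(g_{j_1j_1'}^2+g_{j_2j_2'}^2)/2$. Apply Lemma \ref{expansion}(a) to $J'$ at positions $1$ and $2$, and to $J$ at position $0$. Together with \eqref{frames} this yields
\[
|\Theta_k|^2\le\frac{(27kB)^{2k-2}}{\tau^{2k-4}}\Big(\sum_jw_ja_j^2\Big)\max_i\sum_jw_jg_{ij}^2\le\frac{(27kB)^{2k-2}}{\tau^{2k-4}}\,\kappa^2\chi(t)^2.
\]

Take $\nu=2\ell$ in \eqref{hyper}, and choose $C_1$ so large that $27M\sqrt{\nu M}\,B/\tau\le1/2$. Then
\[
\|\langle\bu,\bW_t\rangle\|_\nu\le27\kappa B\nu\chi(t)\sum_{k\ge2}k^22^{2-k}\le C\kappa B\ell\chi(t).
\]
Since $|\cU|^{1/\nu}\le\sqrt e$, it follows that $\E\|\bW_t\|_{\cU}\le C\kappa B\ell\chi(t)$. By \eqref{split} and \eqref{integrals},
\begin{equation}\label{length}
\int_0^\infty\E\big\|\E[\dot\bU_t\,|\,\bU_t,\zeta]\big\|_{\cU}\,dt\le C\ell^2\Big(\kappa B+\frac\delta B\Big).
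\end{equation}

\emph{The coupling.} Let $\bV_t$ be given by Lemma \ref{transport}. By \eqref{velocity} and \eqref{Pnorm}, $\E|\dot\bV_t|\le\E|\dot\bU_t|=O(t^{-2})$ as $t\to\infty$. Hence $\bV_t$ converges almost surely to a limit $\bV_\infty$, which is a function of $(\bS+\tau\bZ,\zeta)$. By \eqref{velocity} this limit has law ${\cal N}({\bf0},\Sigma+\tau^2I)$ and is independent of $\zeta$. Moreover $\E\|\bV_\infty-\bV_0\|_{\cU}$ is bounded by \eqref{length}.

The matrix $\Sigma''=\Sigma+\tau^2I-\Sigma'$ lies between $0$ and $2\tau^2I$. Using $\bZ'$ to sample from the relevant conditional normal law, write $\bV_\infty=\bG+\bG''$, where $\bG$ and $\bG''$ are independent centered normal vectors with covariances $\Sigma'$ and $\Sigma''$. Being a function of $(\bV_\infty,\bZ')$, the vector $\bG$ is independent of $\zeta$. Finally,
\[
\bS-\bG=(\bV_0-\bV_\infty)-\tau\bZ+\bG''.
\]
By the usual bound on Gaussian maxima, the last two vectors each have expected $\|\cdot\|_{\cU}$ seminorm at most $C\tau\sqrt\ell\le CB\ell^{5/2}$. Together with \eqref{length}, this proves \eqref{mainbound}. \hfill$\Box$

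\end{document}
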